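\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[vlined,ruled,algo2e]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\diam}{\operatorname{diam}}
\def\Qscr{\mathcal{Q}}
\def\Lscr{\mathcal{L}}
\def\Escr{\mathcal{E}}

\title{Improving on tree doubling for the $k$-TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-TSP asks for a shortest tour through a given root that visits at least $k$ points of a metric space.
Its path version is the $k$-stroll problem.

For both problems and every fixed $\epsilon>0$ we give a deterministic $(1+\ln 2+\epsilon)$-approximation algorithm, where $1+\ln 2<1.694$.
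The best published ratios we know of are $2$ for the $k$-TSP (Garg [2005]) and $2+\epsilon$ for $k$-stroll (Chaudhuri, Godfrey, Rao, and Talwar [2003]).
Both are obtained by doubling edges of a tree. We delete tree edges in exchange for closed walks and double only the edges that remain.
\end{abstract}

\section{Introduction}

An instance of the \emph{$k$-TSP} consists of a set $V$ of $n$ vertices, a metric $c$ on $V$, a root $r\in V$, and an integer $k\le n$.
We look for a shortest closed walk that contains $r$ and at least $k$ distinct vertices. For $k=n$ this is the traveling salesman problem (TSP).
In the \emph{$k$-stroll problem} the walk has to lead from a given vertex $s$ to a given vertex $t\ne s$.

These problems have been studied together with the $k$-MST problem, which asks for a cheapest tree on $k$ vertices.
After the first constant-factor approximation by Blum, Ravi, and Vempala~\cite{BRV}, the ratio was improved to $3$ by Garg~\cite{Gar96}, to $2+\epsilon$ by Arora and Karakostas~\cite{AK}, and to $2$ by Garg~\cite{Gar05}.
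For the $k$-TSP, these algorithms find a tree and take every edge twice.
In a similar way, Chaudhuri, Godfrey, Rao, and Talwar~\cite{CGRT} obtain the ratio $2+\epsilon$ for $k$-stroll.
A recent preprint~\cite{kMST} announces the ratio $1.94281$ for the $k$-MST problem. A ratio for trees does not by itself carry over to tours, because doubling loses a factor of two.

For the TSP, Christofides~\cite{Chr} and Serdyukov~\cite{Ser} avoid the doubling by adding a matching that costs at most half of the optimum.
Their argument fails for the $k$-TSP, where the tree and an optimum tour may have only the root in common.
Parity correction does work in the prize-collecting TSP, in which skipped vertices incur penalties~\cite{BKN}, and Alimi~\cite{Ali} recently obtained a ratio slightly below $\frac32$ there.
However, these guarantees also multiply the penalties by the ratio, and so the usual Lagrangian argument cannot turn them into a guarantee for $k$ vertices.

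Our approach resembles the use of edge deletion for parity correction in Traub's algorithm for $T$-tours~\cite{Tra}, which builds on work of Seb\H{o} and van Zuylen~\cite{SvZ}.
These algorithms work with the narrow cuts of an LP solution, and ours with the moats of a primal-dual algorithm.
The result is a deterministic $(1+\ln2+\epsilon)$-approximation algorithm for the $k$-TSP and for $k$-stroll (Theorem~\ref{thm:main}).
Its running time is polynomial for fixed $\epsilon$, with an exponent that grows very quickly in $1/\epsilon$.
We compare with an optimum solution and obtain no bound on an integrality ratio.

\section{Moat growing and edge deletion}\label{sect:moats}

Until the proof of Theorem~\ref{thm:main}, distances between distinct vertices are positive integers, $R$ is the diameter of $V$, and ``polynomial'' means polynomial in $n$ and $R$.
We work in the complete graph on $V$ and write $B(v,\rho):=\{w: c(v,w)\le\rho\}$.
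A \emph{tour} is a connected multigraph that contains $r$ and has only even degrees.
We assume $k\ge2$ and fix an optimum tour $T^*$ with exactly $k$ vertices and length $\OPT$.
The integer $K\ge10$ is a constant that controls the accuracy. The constants hidden by $O(\cdot)$ do not depend on $K$.

We use the following version of the moat growing process of Goemans and Williamson~\cite{GW}.
Every edge $e$ has a \emph{residual length} $x_e$, initially $c(e)$.
Every vertex $v$ has two \emph{accounts}: a \emph{budget} $a_v$, initially equal to a parameter $\Lambda\ge0$, and a \emph{credit} $b_v$, initially $0$.
The \emph{components} are the connected components of $(V,\{e:x_e=0\})$.
A component is \emph{active} if it does not contain $r$ and one of its accounts is positive.
Fix an order of the accounts in which all credits precede all budgets.
In every active component $S$ the first positive account \emph{pays}, i.e., it decreases at rate $4$, and $S$ decreases $x_e$ at rate $1$ for all edges $e$ leaving $S$.

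Let $\sigma_j:=2^j$ and $\tau_j:=\sigma_j/4$, and let $J$ be minimal with $\tau_J\ge R$. Then $\sigma_J<8R$.
\emph{Phase} $0$ is the time interval $[0,1)$, and phase $j\ge1$ is $[\sigma_{j-1},\sigma_j)$.
Between two phases our algorithm will lower some residual lengths and raise some accounts.

To record the payments we use \emph{items} $i=(v,j)$ with $v\in V$ and $0\le j\le J$.
This item is \emph{located} at $v$ and has \emph{index} $j$ and \emph{radius} $\tau_j$.
Its \emph{mass} $u_i$ starts at $0$ and increases at rate $2$ while $a_v$ pays in phase $j$. By $m_i$ we denote its mass at the end of phase $j$.
A subgraph \emph{hits} $i$ if it has a vertex in $B(v,\tau_j)$.
The \emph{state} of the process is the vector $(x,a,b,u)$.

\begin{lemma}\label{lem:load}
Let $W$ be a walk and let $n_t$ be the number of active components that meet $W$ at time $t$.
Then $2\int_0^\sigma n_t\,dt\le c(W)+2\sigma$ for all $\sigma\ge0$.
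If $W$ is closed and contains $r$, then $2\int_0^\infty n_t\,dt\le c(W)$.
\end{lemma}
\begin{proof}
At time $t$, the walk crosses boundaries of active components at least $2n_t-2$ times, and at least $2n_t$ times in the second case.
Each crossing decreases the residual length of $W$ at rate $1$, and residual lengths stay nonnegative.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $N$ be the total number of edges and accounts. If two states differ by at most $\delta$ in every coordinate at the start of a phase, they differ by at most $5^N\delta$ throughout the phase.
\end{lemma}
\begin{proof}
Call a residual length or an account \emph{discrepant} if it is zero in exactly one of the two runs.
Suppose that at some time no discrepant coordinate is decreasing, and let $S$ be active in one run.
Its paying account and the edges leaving $S$ are decreasing, so they are positive in both runs.
Hence in the other run this account lies in an active component $S'\subseteq S$.
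The edges leaving $S'$ are also positive in both runs, so $S'=S$, and the same account pays in both runs.
Thus the two states move with the same velocity.

At all other times the velocities differ by at most $4$ in every coordinate.
Number the coordinates in the order in which they become discrepant, and let $d_l$ be the positive value of the $l$-th one at that moment.
It decreases for time at most $d_l$ afterwards. So $d_l\le\delta+4\sum_{l'<l}d_{l'}$, which gives $d_l\le5^{l-1}\delta$.
The distance of the states never exceeds $\delta+4\sum_l d_l\le5^N\delta$.
\end{proof}

The classical analysis shows that a pruned tree of edges with $x_e=0$, taken twice, costs at most what its vertices have paid. This is $2$ per unit of mass.
By Lemma~\ref{lem:load}, the items located on $T^*$ have mass at most $\OPT$. This explains the ratio $2$.

The algorithms of \cite{SvZ,Tra} delete edges from a tree, correct the parities, and reconnect with doubled edges.
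The edges for parity correction are chosen under a cost function that anticipates the reconnection, and each cut is credited to only one of them.
Traub~\cite{Tra} observed that deletion also helps with the parities: a cut that is expensive to repair may need no repair once an edge is gone.
We also delete tree edges, although we use no lemma of these papers.
A closed walk already has the right parities, and it allows us to delete tree edges that we would otherwise double.
We choose closed walks according to this anticipated saving and credit each item to only one of them.

\section{Outline of our approach}\label{sect:outline}

At each time $\sigma_j$ with $j\le J$ there are $K$ consecutive \emph{stages} $(j,1),\dots,(j,K)$, in which we buy closed walks.
The items of index at most $j$ are \emph{available} in these stages.

Items compete for walks by bidding.
For every item $i=(v,j')$ we fix a probability distribution $f_i=(f_{ij})_{j'\le j\le J}$.
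We also fix a rational $\gamma$ with $\frac{\ln2}{1-1/K}\le\gamma\le\ln2+\frac2K$, so $\gamma<1$.
The \emph{bid} $\beta_i$ starts at $1$. Before every stage $(j,l)$ in which $i$ is available, it is replaced by $\min\{2,\,(1+\gamma f_{ij}/K)\beta_i\}$.
Since $1+y\ge e^{y(1-y)}$ for $y\ge0$, all bids equal $2$ in the last stage.
The \emph{value} of an available item is $\beta_iu_i$.

In stage $(j,l)$ we buy a list of closed walks, each of length at most $2K\sigma_j$, one after the other.
\emph{Buying} $Q$ means the following.
\begin{itemize}\itemsep0pt
\item We set $x_e:=0$ for all edges of $Q$ and add $4\sigma_j$ to the credit of the first vertex of $Q$.
\item The walk \emph{claims} the mass of every available item $i$ that it hits. We add the \emph{refund} $(2-\beta_i)u_i$ to the budget of the vertex at which $i$ is located and set $u_i:=0$.
\end{itemize}
If $Q$ claims total value $w$, its \emph{deficit} is $\max\{0,\,c(Q)+8\sigma_j-w\}$.

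After the list, a stage may buy one more walk $Q$ of length at most $2K\sigma_j$ \emph{partially}, with a parameter $\lambda\in[0,2]$.
With $\lambda_1:=\min\{\lambda,1\}$ and $\lambda_2:=\max\{\lambda-1,0\}$, we multiply the residual lengths on $Q$ by $1-\lambda_1$, add the credit $4\lambda_1\sigma_j$, and claim and refund only a $\lambda_2$-fraction of each mass.
For $\lambda=0$ the state does not change. For $\lambda=2$ it is the same as if $Q$ had been inserted anywhere in the list.

An \emph{execution} is given by $\Lambda$ and the purchases in all stages.
The \emph{price} $p_v$ of a vertex is $\Lambda$ minus its final budget.

\begin{lemma}\label{lem:ball}
If $a_v$ pays in phase $j$, then the component of $v$ contains $B(v,\tau_j)$ at that time.
\end{lemma}
\begin{proof}
We use induction on time. For $j=0$ the ball is $\{v\}$, so let $j\ge1$.
It suffices to show that $v$ has been in active components for time at least $\tau_j$.
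If $v$ never received a refund, this has been the case since time $0$.
Otherwise let $\sigma_{j'}$ be the time of the last refund.
By induction, the responsible walk met the component of $v$. Its residual lengths became zero and it brought the full credit $4\sigma_{j'}$.
This credit stays positive during phase $j'+1$, so $a_v$ does not pay in that phase. Hence $j'\le j-2$.
The budget $a_v$ has been positive since time $\sigma_{j'}$, and $\sigma_{j-1}-\sigma_{j-2}=\tau_j$.
\end{proof}

In particular, budgets pay only in phases $j<J$, so all their payments are recorded by items. Therefore
\begin{equation}\label{eq:price}
\text{$p_v$ is the value claimed from the items at $v$ plus twice their final mass.}
\end{equation}
No component is active from time $2\sigma_J$ on, since it would have been growing for time $\sigma_J\ge R$.
Moreover, by Lemmas~\ref{lem:load} and~\ref{lem:ball}, every walk $W$ satisfies
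\begin{equation}\label{eq:mass}
\sum\{m_i: i\text{ has index at most $j$ and is hit by }W\}\ \le\ c(W)+2\sigma_j .
\end{equation}
So a walk bought at time $\sigma_j$ hits available items of value at most $5K\sigma_j$.

We find the walks using the next lemma, which we prove in Section~\ref{sect:walks}.

\begin{lemma}\label{lem:oracle}
There are a partition $I_0,\dots,I_J$ of the items located on $T^*$ and numbers $C_0,\dots,C_J$, depending only on $T^*$, $c$, and $K$, with the following properties.
The items of $I_j$ have index at most $j$, and
\[ \sum_j C_j\le(1+O(1/K))\OPT+O(R). \]
There is a polynomial-time procedure that receives $j$ and values $0\le w_i\le2m_i$ of the items of index at most $j$, where $m$ comes from an execution.
It either fails or returns a closed walk $Q$ with $c(Q)\le2K\sigma_j$ that hits items of value at least $c(Q)+8\sigma_j$.
It fails only if $w(I_j)\le C_j$.
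\end{lemma}

A \emph{standard} stage calls this procedure and buys the returned walk until the procedure fails.
Every such walk empties an item, so the number of calls is polynomial.
An execution is \emph{admissible} if in every stage $(j,l)$
\begin{itemize}\itemsep0pt
\item[(A1)] the deficits of the walks in the list sum to at most $6K\sigma_j$, and
\item[(A2)] the value of $I_j$ after the stage is at most $C_j+5K\sigma_j$.
\end{itemize}
Standard stages satisfy both conditions.

In Section~\ref{sect:delete} we turn an admissible execution into a tour that is paid for by the prices of its vertices.
In Section~\ref{sect:k} we adjust the execution so that $k$ vertices are visited.
It then remains to bound the price $p(T^*)$ of the vertices of $T^*$.
An item of $I_j$ should not raise its bid before time $\sigma_j$, as it would otherwise pay for poor walks while a good one is still to come.
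We do not know $I_j$, so we learn the distributions $f_i$.

\medskip
\begin{algorithm2e}[H]
\begin{enumerate}\itemsep0pt
\item Start with uniform distributions $f_i$ and repeat steps 2 and 3 polynomially often.
\item Compute an admissible execution and a tour with at least $k$ vertices (Lemma~\ref{lem:k}).
\item For every item $i$ of index $j'$ and every $j\in\{j',\dots,J\}$, let $g_{ij}$ be the average value of $i$ \\ after the stages $(j,1),\dots,(j,K)$. Update $f_i$ by multiplicative weights with losses $g_{ij}$.
\item Return the cheapest of the tours found.
\end{enumerate}
\caption{Moat growing with edge deletion\label{algo}}
\end{algorithm2e}
\medskip

Algorithm~\ref{algo} has an additive error proportional to $R$, which we remove in Section~\ref{sect:overall}.

Several ingredients go back to earlier work.
Buying components that replace tree edges, and the constant $1+\ln2$, come from Zelikovsky's relative greedy algorithm~\cite{Zel}.
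Such components have been combined with moat growing for Steiner forest~\cite{AGHJM,GT}, and Alimi~\cite{Ali} rewards a join for the moats it enters before attaching a doubled forest.
Our dynamic program follows those of Blum et al.~\cite{BCK} and of Traub, Vygen, and Zenklusen~\cite{TVZ}, and we charge shortcuts as for planar spanners~\cite{ADDJS}.
Section~\ref{sect:k} adapts the walk between two executions that Cohen-Addad et al.~\cite{CGLSS} introduced for $k$-median.

\section{Deleting tree edges instead of doubling them}\label{sect:delete}

Fix an execution. Let $\Qscr$ be the family of its walks, including the partially bought ones, and let $\sigma(Q)$ be the time at which $Q$ is bought.
Let $h^*_e:=0$ if $e$ lies on a walk of $\Qscr$. Otherwise let $h^*_e$ be the first time with $x_e=0$, or $\infty$ if there is none.

For Section~\ref{sect:k} we need some freedom.
Let $\Qscr_0\subseteq\Qscr$, and let $Z$ be an edge set containing the edges of all walks in $\Qscr\setminus\Qscr_0$.
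A vector $h$ with $0\le h\le h^*$ is a \emph{schedule} if $x_e\le\frac1n$ at time $h_e$ for every edge $e$ with $h_e<\infty$ that lies neither in $Z$ nor on a walk of $\Qscr_0$.
The basic case is $\Qscr_0=\Qscr$, $Z=\emptyset$, and $h=h^*$.

Given a schedule, start with the graph on $V$ formed by the walks of $\Qscr_0$.
Scan the edges with finite $h_e$ in order of $h_e$, breaking ties by a fixed order, and add an edge if it joins two connected components.
Let $F$ be the set of added edges. Thus we delete every tree edge that a walk makes redundant, even if that walk is bought much later.

In the following we ignore the finitely many times $\sigma_j$.
The \emph{groups} at time $t$ are the connected components of $(V,\{e:h_e\le t\})$.
Every component at time $t$ and every walk of $\Qscr$ lies within one group.
A group is \emph{dead} at time $t$ if it contains neither $r$, nor a positive account, nor a walk $Q$ with $\sigma(Q)>t$. Otherwise it is \emph{alive}.

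Take the walks of $\Qscr_0$ and two copies of $F$, and keep only the connected component of $r$.
While some dead group, of any time, is left by exactly one remaining edge of $F$, delete its vertices.
This preserves connectivity and even degrees, so the result is a tour $H$. Let $U$ be its vertex set.
We prune in a fixed order, so that for a given execution $U$ depends only on $h$, and not on $\Qscr_0$ or $Z$.

\begin{lemma}\label{lem:upper}
If the execution is admissible, then
\[ c(H)\ \le\ p(T^*)+\Lambda(|U|-k)+2c(Z)+O(K^2R). \]
\end{lemma}
\begin{proof}
We first note that the accounts of a group $X$ that is dead at time $t$ remain empty forever.
Indeed, the first later increase would be a credit from a walk that meets $X$, or a refund for an item whose mass was created before $t$.
In the latter case the walk also meets $X$, by Lemma~\ref{lem:ball}. So $X$ would contain a walk bought after $t$.

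The set $V\setminus U$ is a union of dead groups, because the connected components without $r$ are dead groups at a late time.
Hence $p_v=\Lambda$ for $v\notin U$. Moreover:
\begin{itemize}
\item[($*$)] If a group $X$ at time $t$ meets $U$, then $U$ contains every vertex of $X$ with a positive account at time $t$, and every walk in $X$ that is bought after $t$.
\end{itemize}
Otherwise this vertex or walk would meet a dead group $Y\subseteq V\setminus U$. This group must belong to a time after $t$, and so $X\subseteq Y$, a contradiction.

Let $F_U$ be the set of edges of $F$ in $H$, and let $N_t$ be the number of groups at time $t$ that are alive, meet $U$, and do not contain $r$.
The edges of $F_U$ with $h_e>t$ form a tree on the groups that meet $U$.
Dead groups have degree at least two in this tree, so the degrees of the alive groups sum to at most $2N_t$.
Every active component lies in an alive group, and an edge of $F_U\setminus Z$ has lost all but $\frac1n$ of its length through growth by time $h_e$. Therefore
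\[ c(F_U)\ \le\ c(Z)+1+2\int_0^\infty N_t\,dt . \]

Let $\Qscr_U$ be the family of walks in $\Qscr$ that lie in $U$. The other walks do not meet $U$.
By ($*$), a group counted by $N_t$ contains a walk of $\Qscr_U$ bought after $t$, or else it contains an active component whose paying account belongs to $U$.
Groups of the first kind contribute at most $\sum_{Q\in\Qscr_U}\sigma(Q)$ to the integral, and so do groups in which a credit pays.
In the remaining case a budget pays in a group that contains no walk bought after $t$.
By Lemma~\ref{lem:ball} the corresponding item is never claimed.
Hence this case contributes at most $\frac12\bar u$, where $\bar u$ is the final mass of the items located in $U$. We obtain
\[ c(H)\ \le\ \sum_{Q\in\Qscr_U}\big(c(Q)+8\sigma(Q)\big)+2\bar u+2c(Z)+2 . \]

By Lemma~\ref{lem:ball} and ($*$), all mass claimed by $\Qscr_U$ is located in $U$.
By (A1), and since each stage has at most one partial walk, all deficits sum to $\sum_jK\cdot O(K\sigma_j)=O(K^2R)$.
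So \eqref{eq:price} gives $c(H)\le p(U)+2c(Z)+O(K^2R)$.
Finally, all prices are at most $\Lambda$, and thus
\[ p(U)\ =\ p(V)-\Lambda(n-|U|)\ \le\ p(T^*)+\Lambda(n-k)-\Lambda(n-|U|). \qedhere \]
\end{proof}

\section{Finding closed walks}\label{sect:walks}

The goal of this section is Lemma~\ref{lem:oracle}.
We first describe a dynamic program that guesses the edges of a path in cuts which the path crosses only a few times. We use it again in Section~\ref{sect:overall}.

Let $P$ be a simple path in which every vertex $a$ has a radius $\Delta_a\ge0$, and write $B_a:=B(a,\Delta_a)$.
For $X\subseteq V$ let $P_X$ consist of the vertices $a$ of $P$ with $B_a\cap X\ne\emptyset$ and the edges of $P$ with both ends in $X$.
A vertex $a$ of $P_X$ is \emph{inner} if $B_a\subseteq X$ and $a$ has two neighbors in $P_X$. Otherwise it is a \emph{terminal} of $X$.
The terminals cut $P_X$ into paths, the \emph{strands}, where an isolated terminal also counts as a strand.
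The \emph{skeleton} $\Pi_X$ is the graph on the terminals that has an edge between the two ends of each nontrivial strand.
We set
\[ d(X):=\sum_{Y\text{ strand}}\diam(Y)\qquad\text{and}\qquad \|X\|:=c(P_X)+\sum_{a\text{ inner}}\Delta_a . \]
Then $d(X)\le\|X\|$. A \emph{cell of order $D$} is a nonempty intersection of at most $D$ balls and complements of balls.

\begin{lemma}\label{lem:split}
For every $\eta\in(0,1)$ there are constants $D$ and $M$ such that the following holds for all $P$ and all radii.
Starting with $V$, one can recursively split sets into two parts such that every set that occurs is a cell of order $D$ with at most $M$ terminals, and the final sets satisfy $\sum_Xd(X)\le2\eta\|V\|$.
\end{lemma}
\begin{proof}
Consider a set $X$ with $q$ terminals, and hence at most $q$ strands, such that $d(X)>\eta\|X\|$.
In every strand $Y$ choose a vertex $z_Y$ that has distance $\diam(Y)$ from some vertex of $Y$.
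Call a ball $B(z_Y,\rho)$ \emph{good} if the number of edges of $P_X$ that leave it, plus the number of inner vertices $a$ for which $B_a$ meets both it and its complement, is at most $4q/\eta$.
An edge $e$ is counted for a set of radii $\rho$ of measure at most $c(e)$, and a vertex $a$ for a set of measure at most $2\Delta_a$.
So the radii of the balls around $z_Y$ that are not good have measure at most $\eta\|X\|/(2q)$.
Since $Y$ leaves $B(z_Y,\rho)$ for all $0\le\rho<\diam(Y)$, the edges of $Y$ that leave a good ball have total length at least $\diam(Y)-\eta\|X\|/(2q)$.
Summed over all strands, this is at least $\frac\eta2\|X\|$.

Split $X$ along the good balls around the first center, in order of increasing radius. Then split every part along the good balls around the second center, and so on, skipping splits with an empty side.
The final parts $X'$ satisfy $\sum\|X'\|\le(1-\frac\eta2)\|X\|$.
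Every set that occurs is the intersection of $X$ with at most $2q$ good balls or their complements.
A terminal of such a set that was inner in $X$ is counted for one of these balls, either itself or through an incident edge.
So there are at most $q+8q^2/\eta$ terminals.

We apply this step for $\lceil\frac2\eta\ln\frac1\eta\rceil$ rounds, each time to all current sets with $d(X)>\eta\|X\|$.
As $V$ has at most two terminals, the orders and the numbers of terminals are bounded in terms of $\eta$.
The final sets with $d(X)\le\eta\|X\|$ contribute at most $\eta\|V\|$.
For the others, $\sum\|X\|$ has dropped by a factor $1-\frac\eta2$ in every round and is now at most $\eta\|V\|$.
\end{proof}

For a graph $\Pi$, a \emph{$\Pi$-solution} is a multigraph $H$ with $V(\Pi)\subseteq V(H)$ and the same odd-degree vertices as $\Pi$, such that every connected component of $\Pi$ lies in one of $H$, and every connected component of $H$ meets $V(\Pi)$.
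If $\Pi$ is a single edge $\{s,t\}$, this is an $s$-$t$-walk.
Suppose that items with locations, radii, and nonnegative values are given. The \emph{value of $H$ in $X$} is the total value of the items located in $X$ that $H$ hits.
A \emph{base procedure} receives a cell $X$ and a graph $\Pi$ with at most $M$ vertices, and lists $\Pi$-solutions in polynomial time.

\begin{lemma}\label{lem:dp}
Given $\eta$, a base procedure, a graph $\Pi$ with at most two vertices, and a polynomially bounded integer $\ell$, we can compute in polynomial time a $\Pi$-solution of length at most $\ell$, or report none, with the following guarantee.
Let $P$ be a path with radii and $\Pi_V=\Pi$, and consider the final sets $X$ from Lemma~\ref{lem:split}.
If the base procedure lists a solution $H_X$ for each $(X,\Pi_X)$ and
$c(P)+\sum_X\big(c(H_X)-c(P_X)\big)\le\ell$,
then a solution is returned, and its value in $V$ is at least the sum of the values of the $H_X$ in $X$.
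\end{lemma}
\begin{proof}
For every cell $X$ of order $D$, every graph $\Pi'$ with at most $M$ vertices, and every integer $\ell'\le\ell$, we store a candidate of length at most $\ell'$ and maximum value in $X$. We process the cells in order of increasing size.
The candidates are the solutions listed by the base procedure and all multigraphs $H_1+H_2+E_0$ of the following form.
The set $X$ is partitioned into cells $X_1,X_2$, the solutions $H_1,H_2$ are stored for $(X_1,\Pi_1)$ and $(X_2,\Pi_2)$, and $E_0$ is a set of edges on $V(\Pi_1)\cup V(\Pi_2)$ such that $\Pi_1+\Pi_2+E_0$ is a $\Pi'$-solution.
Then $H_1+H_2+E_0$ is also a $\Pi'$-solution, and its value in $X$ is at least the sum of the two stored values.
There are polynomially many entries and candidates.

Now consider a split of $X$ into $X_1,X_2$ from Lemma~\ref{lem:split}, and let $E_0$ consist of the edges of $P$ between $X_1$ and $X_2$.
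An inner vertex of one part is inner in $X$ and does not belong to the subgraph of the other part.
Hence $\Pi_{X_1}+\Pi_{X_2}+E_0$ is a subdivision of $\Pi_X$, and so it is a $\Pi_X$-solution.
The guarantee follows by induction along the splits.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
\emph{Cutting $T^*$ into pieces.}
Remove an edge of $T^*$ to obtain a path that starts at $r$. We shorten this path in rounds $j=0,\dots,J$.
In round $j$, partition its vertices into consecutive \emph{segments}. A segment extends from its \emph{start} $s$ for as long as the vertices stay in $B(s,\tau_j)$.
For $j<J$, a segment is \emph{heavy} if its length is at least $K\sigma_j$. We delete all vertices of a heavy segment except for its start, and shortcut the path.
In round $J$ there is only one segment. We call it heavy and delete all of it.

For $j<J$, deleting a heavy segment of length $L$ shortens the path by at least $L-\tau_j\ge(1-\frac1{4K})L$.
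So all heavy segments together have length at most $(1+\frac1K)\OPT$.
Cut every heavy segment of round $j$ into edge-disjoint paths, the \emph{pieces of round $j$}, of length at most $(K+1)\sigma_j$, all but the last of which have length at least $K\sigma_j$.
This is possible because a segment has diameter at most $\sigma_j/2$.
The numbers $\sigma_j$, summed over all pieces of all rounds, total at most $\frac4K\OPT+\sigma_J$.

We claim that
\begin{equation}\label{eq:stretch}
c(Y)\le18K\diam(Y)\qquad\text{for every subpath $Y$ of a piece.}
\end{equation}
Consecutive starts in round $j'$ are more than $\tau_{j'}$ apart.
So after round $j'<J$, a subpath of diameter at most $\tau_{j'}$ meets at most two segments and has length at most $2K\sigma_{j'}+\tau_{j'}\le9K\tau_{j'}$.
This remains true in later rounds, since their new edges are longer than $\tau_{j'}$.
Now let $Y$ be a nontrivial subpath of a piece of round $j$, and let $j'$ be minimal with $\diam(Y)\le\tau_{j'}$. Then $\tau_{j'}<2\diam(Y)$.
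If $j'<j$, the above bound gives \eqref{eq:stretch}. Otherwise $c(Y)\le(K+1)\sigma_j\le8(K+1)\diam(Y)$.

\emph{Assigning the items.}
For each item $(v,j')$ located on $T^*$, place a token on $v$.
When a vertex $a$ is deleted in round $j$, we choose a piece $P$ of this round that contains $a$.
Tokens on $a$ with $j'\le j$ are assigned to $P$, and $a$ is their \emph{anchor}. The other tokens on $a$ move to the start of the segment.
Let $I_P$ be the set of items assigned to $P$, and let $I_j$ be the union of these sets over the pieces of round $j$.

In the chosen piece $P$ we give $a$ the radius $\Delta_a:=2\tau_{j''}$, where $j''<J$ is the last round in which $a$ was the start of a heavy segment. If there is no such round, or if $a$ was not chosen for the piece, its radius is $0$.
A token of index $j'$ moves only in rounds before $j'$, and by at most $\tau_{j''}$ in round $j''$.
Hence an item $(v,j')$ with anchor $a$ satisfies
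\begin{equation}\label{eq:anchor}
c(v,a)\le\min\{\Delta_a,\tau_{j'}\}.
\end{equation}
Let $\Delta(P)$ be the sum of the radii in $P$. Each heavy segment accounts for at most one positive radius, so $\sum_P\Delta(P)\le\frac1K\OPT$.
Define $C_j$ as the sum of $c(P)+27\sigma_j+36\Delta(P)$ over the pieces of round $j$. Then $\sum_jC_j$ is bounded as required.

\emph{The procedure.}
We apply Lemma~\ref{lem:dp} with $\eta:=1/(72K^2)$ and the base procedure that lists only $\Pi$ itself.
We do so for all single edges and single vertices $\Pi$, and for all $\ell\le(K+1)\sigma_j$.
We close each resulting walk by the edge between its ends, and return a closed walk with the required properties if one occurs.

Let $P$ be a piece of round $j$. By \eqref{eq:stretch} and Lemma~\ref{lem:split}, the final sets satisfy
\[ \sum_Xc(P_X)\ \le\ 36K\eta\,\big(c(P)+\Delta(P)\big)\ \le\ \sigma_j+\Delta(P), \]
and so $\sum_X\|X\|\le\sigma_j+2\Delta(P)$.
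Consider an item $(v,j')\in I_P$ that is located in a final set $X$ and is not hit by $\Pi_X$.
By \eqref{eq:anchor}, its anchor is an inner vertex of a strand $Y$ of $X$, and $Y$ hits the item.
Let $\|Y\|$ be $c(Y)$ plus the radii of the inner vertices of $Y$.
The ends of $Y$ are within distance $\|Y\|$ of $v$ and do not hit the item, so $\sigma_{j'}=4\tau_{j'}<4\|Y\|$.
By \eqref{eq:mass}, all such items for the strand $Y$ have value at most $2(c(Y)+8\|Y\|)\le18\|Y\|$.

Since $c(\Pi_X)\le c(P_X)$, Lemma~\ref{lem:dp} with $\ell=c(P)$ yields a walk between the ends of $P$ of length at most $c(P)$ and value at least $w(I_P)-18\sigma_j-36\Delta(P)$.
Closing it costs at most $\sigma_j$, and the closed walk has length at most $2K\sigma_j$.
So if the procedure fails, then $w(I_P)\le c(P)+27\sigma_j+36\Delta(P)$ for every piece of round $j$, and hence $w(I_j)\le C_j$.
\end{proof}

\section{Visiting $k$ vertices}\label{sect:k}

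The bound of Lemma~\ref{lem:upper} depends on $|U|$. Here we remove this dependence.

\begin{lemma}\label{lem:k}
For any rational distributions $f_i$, we can compute in polynomial time an admissible execution and a tour with at least $k$ vertices and length at most $p(T^*)+O(K^2R)$.
\end{lemma}

The proof finds two almost identical executions whose tours have too few and enough vertices, respectively. The following lemma combines two such tours.

\begin{lemma}\label{lem:mix}
Let $G_0$ be a multigraph on $V$ with even degrees.
Let $F,F'$ be edge sets that are forests after contracting the connected components of $G_0$, with $|F\setminus F'|\le1$ and $|F'\setminus F|\le1$.
Let $U,U'$ be unions of connected components of $G_0$ that induce tours $H$ in $G_0+2F$ and $H'$ in $G_0+2F'$, respectively.
If $k=(1-\mu)|U|+\mu|U'|$ with $\mu\in[0,1]$, we can compute a tour with at least $k$ vertices and length at most $(1-\mu)c(H)+\mu c(H')+14R$.
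\end{lemma}
\begin{proof}
Let $A:=U\cap U'$, and let $H_A$ be the subgraph of $G_0+2(F\cap F')$ induced by $A$.
In the contracted forest $F\cap F'$, each of $U$ and $U'$ induces at most two subtrees.
So $H_A$ has at most four connected components, and we join them to $r$ by doubled edges of total length at most $6R$.

The edges of $H'$ outside $H_A$ form closed walks that start in $A$ and together visit $U'\setminus A$.
Arrange these walks consecutively on a circle of circumference $c(H')-c(H_A)$, and mark one occurrence of each vertex of $U'\setminus A$.
By averaging, some arc covering a $\mu$-fraction of the circle contains at least $\mu|U'\setminus A|$ marks. We may assume that it starts at a mark.
The arc consists of complete closed walks and at most two open walks, which we close through $r$ at cost at most $4R$.
We do the same for $H$ with the fraction $1-\mu$.
The union of all these parts is a tour of the claimed length with at least $|A|+(1-\mu)|U\setminus A|+\mu|U'\setminus A|=k$ vertices.
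\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:k}]
Call an execution \emph{small} if $|U|<k$ for the schedule $h^*$, and \emph{large} otherwise.
With standard stages, $\Lambda=0$ gives $U=\{r\}$. For $\Lambda=9\sigma_J$ no budget runs out, so $U=V$.

Number the stages $1,\dots,S$. Let $\delta_{s+1}:=5^N(J+2)\delta_s$, where $\delta_0$ is chosen such that $\delta_{S+1}=1/(2n(J+1))$.
For $s=0,\dots,S$ we construct admissible executions $\Escr$ and $\Escr'$, one small and one large, such that
\begin{itemize}\itemsep0pt
\item all stages after $s$ are standard,
\item the parameters $\Lambda$, and the states up to the end of stage $s$, differ by at most $\delta_s$, and
\item in each stage up to $s$, the two families of walks differ in at most one walk.
\end{itemize}
For $s=0$ we use binary search on $\Lambda$.

\emph{Advancing by one stage.}
Let stage $s+1$ take place at time $\sigma_j$, and let $\Lscr$ and $\Lscr'$ be its lists in $\Escr$ and $\Escr'$.
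By Lemma~\ref{lem:cont}, the states before this stage differ by at most $5^N\delta_s$.
So if we buy $\Lscr'$ in the state of $\Escr$, its deficits sum to at most $1$, and it leaves value at most $C_j+1$ on $I_j$.

Working in the state of $\Escr$, we transform $\Lscr$ into $\Lscr'$ by inserting or removing one walk at a time.
Suppose the current list begins with a prefix of $\Lscr'$, its other walks have no deficit, and it leaves value at most $C_j$ on $I_j$. This holds for $\Lscr$ with the empty prefix.
Insert the next walk of $\Lscr'$ behind the prefix.
It takes value at most $5K\sigma_j$ away from later walks, so the deficits now sum to at most $5K\sigma_j+1$.
While a walk behind the extended prefix has a deficit, remove it, and then append walks from Lemma~\ref{lem:oracle} until the procedure fails.
A removal increases no deficit and releases value at most $5K\sigma_j$, and the appended walks have no deficit.
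Afterwards the assumption holds for the extended prefix.
Once the prefix is all of $\Lscr'$, remove the other walks, starting from the end.
All these lists satisfy (A1) and (A2).
Their number is polynomial, because every walk without deficit empties an item.

Complete each list to an execution, using the past of $\Escr$ and standard stages afterwards, and put $\Escr'$ at the end of this sequence.
The sequence starts with $\Escr$, so it contains two consecutive executions of which one is small and one is large.
If the second of them is $\Escr'$, both buy $\Lscr'$ in stage $s+1$. This increases the distance of the states by a factor of at most $J+2$, so they form the next pair.
Otherwise they have the same past, and their lists differ in one walk $Q$.
Buying the shorter list and then $Q$ partially satisfies (A1) and (A2) for every $\lambda\in[0,2]$.
The resulting state is piecewise linear in $\lambda$ with polynomially bounded slope.
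Binary search on $\lambda$, in which the two given executions stand for $\lambda=0$ and $\lambda=2$, yields the next pair.

\emph{Combining the last pair.}
For $s=S$, Lemma~\ref{lem:cont} shows that the states of $\Escr$ and $\Escr'$ differ by at most $\delta_{S+1}$ at all times.
Let $\Qscr_0$ consist of the walks that both executions buy in the same stage, and let $Z$ consist of the edges of all their other walks. Then $c(Z)=O(K^2R)$.
Let $h$ and $h'$ be the vectors $h^*$ of the two executions, and let $\bar h:=\min\{h,h'\}$.
Change $h$ into $\bar h$ one coordinate at a time. Since the states are close, all these vectors are schedules for $\Escr$.
Then change $\bar h$ into $h'$ in the same way, using schedules for $\Escr'$.

This gives a sequence of tours. It starts and ends with the vertex sets that define small and large, so two consecutive tours satisfy $|U|<k\le|U'|$, in some order.
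Changing the position of one edge in the scanning order removes at most one edge from $F$ and adds at most one. So Lemma~\ref{lem:mix} applies, with $G_0$ formed by $\Qscr_0$.
By Lemma~\ref{lem:upper}, both tours have length at most $p(T^*)+\Lambda(|U|-k)+O(K^2R)$, with $U$ the respective vertex set.
Here we may take $p$ and $\Lambda$ from $\Escr$, since using those of $\Escr'$ changes the bound by $O(1)$.
The terms with $\Lambda$ cancel in the convex combination of Lemma~\ref{lem:mix}.

Finally, a phase has at most $N$ events, whose times are obtained by dividing by $1$, $2$, or $4$. The bids and the numbers $\delta_s$ have polynomial size.
Hence all numbers have polynomial size, and the binary searches take polynomially many steps.
\end{proof}

\section{Proof of the overall approximation ratio}\label{sect:overall}

We first complete the analysis of Algorithm~\ref{algo}.

\begin{lemma}\label{lem:additive}
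Algorithm~\ref{algo} computes in polynomial time a tour with at least $k$ vertices and length at most
$(1+\ln2+O(1/K))\OPT+O(K^2R)$.
\end{lemma}
\begin{proof}
Consider one iteration and an item $i$.
Let $\beta^1,\dots,\beta^L$ be its bids in the stages in which it is available, and let $u^1,\dots,u^L$ be its masses after these stages. Put $\beta^0:=1$ and $u^0:=m_i$.
By \eqref{eq:price} and $\beta^L=2$, the item contributes
\[ \sum_{s=1}^L\beta^s(u^{s-1}-u^s)+2u^L\ =\ m_i+\sum_{s=1}^L(\beta^s-\beta^{s-1})\,u^{s-1} \]
to the price of its vertex.
In a stage at time $\sigma_j$ we have $\beta^s-\beta^{s-1}\le\gamma f_{ij}\beta^s/K\le2/K$.
So replacing $u^{s-1}$ by $u^s$ in the last sum loses at most $\frac2Km_i$, and the contribution is at most $(1+\frac2K)m_i+\gamma\sum_jf_{ij}g_{ij}$.
Let $I$ be the set of items located on $T^*$. Lemma~\ref{lem:load} gives $m(I)\le\OPT$, and therefore
\begin{equation}\label{eq:learner}
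p(T^*)\ \le\ \big(1+\tfrac2K\big)\OPT+\gamma\sum_{i\in I}\sum_jf_{ij}g_{ij}.
\end{equation}
On the other hand, (A2) and Lemma~\ref{lem:oracle} imply
\begin{equation}\label{eq:expert}
\sum_j\sum_{i\in I_j}g_{ij}\ \le\ \sum_j(C_j+5K\sigma_j)\ \le\ (1+O(1/K))\OPT+O(KR).
\end{equation}

We use the following guarantee of the multiplicative weights method (see \cite{AHK}).
For $T$ iterations, at most $J+1$ options, and arbitrary losses in $[0,G]$, the average loss of the chosen distributions exceeds that of every fixed option by at most $O\big(G\sqrt{\log(J+2)/T}\big)$.
In our case $G=4\sigma_J=O(R)$. So for a polynomial $T$, the excess summed over all $n(J+1)$ items is $O(R)$.
To keep the numbers small, we round the losses to multiples of $1/(n(J+1))$, which changes these sums by $O(1)$.

The sets $I_j$ are the same in all iterations, so for $i\in I_j$ we may compare with the fixed option $j$.
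Averaging \eqref{eq:learner} and \eqref{eq:expert} over the iterations, we find that in some iteration
\[ p(T^*)\ \le\ (1+\gamma+O(1/K))\OPT+O(KR). \]
The claim follows from Lemma~\ref{lem:k} and $\gamma\le\ln2+\frac2K$.
\end{proof}

The additive error disappears when we use Algorithm~\ref{algo} as a base procedure.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$ there is a deterministic polynomial-time $(1+\ln2+\epsilon)$-approximation algorithm for the $k$-TSP and for the $k$-stroll problem.
\end{theorem}
\begin{proof}
It suffices to consider $k$-stroll. For the $k$-TSP we try every vertex $t$ as the last vertex of the tour and add the edge $\{t,r\}$.
Let $P$ be an optimum $s$-$t$-path, which we may assume to be simple, and let $\epsilon\le\frac14$ be rational.

Guess the largest length $\omega$ of an edge of $P$. The case $\omega=0$ is trivial.
Remove all vertices at distance more than $n\omega$ from $s$, and replace each distance $c(v,w)$ with $v\ne w$ by $\lfloor n\,c(v,w)/(\epsilon\omega)\rfloor+1$.
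This gives a metric with positive integer distances and $R=O(n^2/\epsilon)$, and it loses a factor of at most $1+\epsilon$.
By Lemma~\ref{lem:additive} there is a constant $C$ such that we can solve $k$-TSP instances on subsets of $V$ with length at most $\alpha:=1+\ln2+\epsilon<2$ times the optimum plus $C$ times the diameter of the subset.

We apply Lemma~\ref{lem:dp} with $\eta:=\epsilon/(4C+16)$, all $\Delta_a=0$, and one item of radius $0$ and value $1$ at each vertex.
Let $X$ be a final set with $q$ strands, and let $L:=c(P_X)$.
If $L=0$, we take $H_X:=\Pi_X$. Otherwise let $\zeta:=\eta L/q$.
For every strand $Y$ choose a set $N_Y\subseteq V(Y)$ that contains its ends and has distance at most $\zeta$ from every vertex of $Y$. A total of $2q+q/\eta$ vertices suffices.
Let $X_Y$ be the set of vertices of $X$ within distance $\zeta$ of $N_Y$.
Partition the strands into classes according to the connected components of the intersection graph of the sets $X_Y$.

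For each class, the union of its sets $X_Y$ has diameter at most $\sum_Y(\diam(Y)+2\zeta)$, where the sum is over the class.
Close each of its strands by one edge, and link the strands by doubled edges of length at most $2\zeta$.
This gives a tour through the vertices of these strands of length at most $\sum_Y(c(Y)+\diam(Y)+4\zeta)$.
We run Algorithm~\ref{algo} on the union, with one of its terminals as the root and with the number of vertices on its strands in place of $k$.
Let $H_X$ consist of $\Pi_X$ and the tours for all classes.
The unions are disjoint, so $H_X$ is a $\Pi_X$-solution with at least $|V(P)\cap X|$ vertices in $X$. Moreover,
\[ c(H_X)\ \le\ d(X)+\alpha\big(L+d(X)+4\eta L\big)+C\big(d(X)+2\eta L\big)\ \le\ \alpha L+(C+4)\big(d(X)+2\eta L\big). \]
The base procedure enumerates $L$, the sets $N_Y$, and the numbers of vertices for the classes.
There are polynomially many choices, so it can list $H_X$ in polynomial time.

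By Lemma~\ref{lem:split} we have $\sum_Xd(X)\le2\eta\,c(P)$, and hence
\[ c(P)+\sum_X\big(c(H_X)-c(P_X)\big)\ \le\ \alpha\,c(P)+(C+4)\cdot4\eta\,c(P)\ =\ (\alpha+\epsilon)\,c(P). \]
Trying all $\ell\le3nR$ in Lemma~\ref{lem:dp}, we find an $s$-$t$-walk with at least $k$ vertices and at most this length.
The overall ratio is $(1+\epsilon)(1+\ln2+2\epsilon)$, and rescaling $\epsilon$ finishes the proof.
\end{proof}

\end{document}
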